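\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=1.2in,vmargin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Aut}{\operatorname{Aut}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

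\title[Silverman's theorem in positive characteristic]{Silverman's theorem on integral points in orbits in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a rational function of degree at least $2$ over a global function field of characteristic $p$, let $\alpha$ be a point with infinite orbit, and let $\beta$ be a non-exceptional point. We show that the local height of $f^n(\alpha)$ relative to $\beta$ is negligible compared with its Weil height, as Silverman proved over number fields, unless an iterate of $f$ is a quotient of an iterate of an Artin--Schreier polynomial $z-z^Q$. Conversely, every such map gives a counterexample. For arbitrary $f$, the indices $n$ at which $f^n(\alpha)$ is integral or quasi-integral relative to $\beta$ lie in finitely many sets of the form $\{rp^j+r'\colon j\ge 0\}$.
\end{abstract}

\maketitle

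\section{Introduction}

Siegel's theorem on integral points of an elliptic curve over $\Q$ has a strong form: the numerator and the denominator of the $x$-coordinate of a rational point of large height have almost the same number of digits. Silverman \cite{Sil93} found the dynamical analogue. Let $f$ be a rational function of degree at least $2$ over a number field $K$, let $\alpha\in\bP^1(K)$ have infinite orbit, and suppose that $\beta\in\bP^1(K)$ is not \emph{exceptional}, that is, $\bigcup_{n\ge0}f^{-n}(\beta)$ is infinite. Then, at every place $v$,
\begin{equation}
\label{eq:limit}
\lim_{n\to\infty}\frac{\lambda_v(f^n(\alpha),\beta)}{h(f^n(\alpha))}=0,
\end{equation}
where $h$ is the Weil height and $\lambda_v$ is minus the logarithm of the $v$-adic chordal distance. In particular, only finitely many points of the orbit are $S$-integral relative to $\beta$.

The proof rests on Roth's theorem, which is false in positive characteristic by an example of Mahler \cite{Mah49}. The substitutes for it, such as the theorem of Lasjaunias and de Mathan \cite{LdM96}, exclude certain algebraic elements and give an exponent of about half the degree. This is too weak for \eqref{eq:limit}. In this paper we determine exactly which maps satisfy Silverman's theorem over global function fields, and we describe how it fails for the others.

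From now on $K$ is a finite extension of $\F_p(t)$, and $k$ is the algebraic closure of $\F_p$ in $\Kb$. We identify a place $v$ of $K$ with its normalized valuation, extend it to $\Kb$, and write $\deg(v)$ for its degree over $\F_p$. For $y=(y_0:y_1)\in\bP^1(K)$ and $\beta=(\beta_0:\beta_1)\in\bP^1(\Kb)$ we put
\begin{align*}
h(y)&=-\sum_v\deg(v)\min_i v(y_i),\\
\lambda_v(y,\beta)&=\deg(v)\Bigl(v(y_0\beta_1-y_1\beta_0)-\min_i v(y_i)-\min_i v(\beta_i)\Bigr).
\end{align*}
Given a finite set $S$ of places, $y$ is \emph{$S$-integral} relative to $\beta\in\bP^1(K)$ if $\lambda_v(y,\beta)=0$ for all $v\notin S$. A \emph{$p$-progression} is a set $\{rp^j+r'\colon j\in\N_0\}\cap\N_0$ with $r,r'\in\Q$. We allow $r=0$, so singletons are $p$-progressions.

\begin{defn}
For a power $Q>1$ of $p$, let $\wp_Q(z)=z-z^Q$. A rational function $f\in\Kb(z)$ is \emph{of Artin--Schreier type} if
$$f^m\circ\pi=\pi\circ\wp_Q^{\ell}$$
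for some $Q$, some positive integers $m,\ell$, and some nonconstant $\pi\in\Kb(z)$. Here the exponents denote iteration.
\end{defn}

We prove the following.

\begin{thm}
\label{thm:main}
Let $f\in K(z)$ have degree $d\ge2$, let $\alpha\in\bP^1(K)$ have infinite orbit, and let $\beta\in\bP^1(K)$ be non-exceptional. For a place $v$ of $K$ and $\varepsilon>0$, let
$$R:=\{n\in\N_0\colon \lambda_v(f^n(\alpha),\beta)\ge\varepsilon\, h(f^n(\alpha))\}.$$
\begin{enumerate}
\item[(i)] The set $R$ is contained in a finite union of $p$-progressions.
\item[(ii)] If $f$ is not of Artin--Schreier type, then $R$ is finite. Thus \eqref{eq:limit} holds.
\end{enumerate}
\end{thm}

\begin{remark}
The hypothesis in (ii) cannot be weakened. For every $f$ of Artin--Schreier type, \eqref{eq:limit} fails for suitable $\alpha$, $\beta$ and $v$ over a finite extension of $K$ (see Proposition~\ref{prop:converse}).
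\end{remark}

Theorem~\ref{thm:main} gives the same two conclusions for the set of $n$ such that $f^n(\alpha)$ is $S$-integral relative to $\beta$ (see Corollary~\ref{cor:integral}). It also has a consequence for maps over finite fields: unless $f$ is of Artin--Schreier type, the multiplicity of a given point as a fixed point of $f^n$ is $o(d^n)$ (see Corollary~\ref{cor:mult}).

The closest earlier result is due to Carney, Hindes and Tucker \cite{CHT23}. They proved that an orbit has finitely many $S$-integral points relative to a non-exceptional point when $f$ is not \emph{isotrivial}, that is, not conjugate over $\Kb$ to an element of $k(z)$. Their proof uses a theorem of Wang \cite{Wan99} on integral points. Before that, Huang, Sun and Wang \cite{HSW14} obtained finiteness statements under additional hypotheses, and Ghioca and Tucker \cite{GT07} treated Drinfeld modules of generic characteristic by means of linear forms in logarithms. To our knowledge, the limit \eqref{eq:limit} was open even for non-isotrivial maps, and for isotrivial maps the integrality problem was open as well.

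The next two examples show how $p$-progressions arise. The identity behind them is classical.

\begin{example}
\label{ex:1}
Let $K=\F_p(t)$, $f=\wp_p$ and $\alpha=\beta=t$, and let $v$ be the place $t=0$. If $n$ is a power of $p$, then $f^n(t)=t-t^{p^n}$. The quotient in \eqref{eq:limit} is then equal to $1$, and $f^n(\alpha)$ is $\{0,\infty\}$-integral relative to $\beta$.
\end{example}

\begin{example}
\label{ex:2}
The polynomial $f(z)=z(1-z)^{p-1}$ satisfies $f\circ\pi=\pi\circ\wp_p$ with $\pi(z)=z^{p-1}$. If $n$ is a power of $p$, then
$$f^n(t)=t\bigl(1-t^{(p^n-1)/(p-1)}\bigr)^{p-1}.$$
With $\alpha,\beta,v$ as before, the quotient in \eqref{eq:limit} tends to $1/(p-1)$ along the powers of $p$.
\end{example}

The proof starts from the fact that approximations which badly violate Roth's inequality are restrictions, to graphs of powers of Frobenius, of finitely many functions on a product of two curves. If $R$ is infinite, we obtain in this way a whole backward orbit of $f$ made of functions on products of curves. This forces $f$ to be isotrivial. The two factors then give two commuting Galois actions on the backward orbit, and from these we construct an algebraic group. On that group the orbit is a linear recurrence sequence, and the problem becomes a unit equation.

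Section~\ref{sec:technical} contains the auxiliary results. We treat purely inseparable maps and non-isotrivial maps in Section~\ref{sec:noniso}, and we complete the proof in Section~\ref{sec:iso}.

\section{Technical background}
\label{sec:technical}

Throughout, $d_s$ denotes the separable degree of $f$. We use two standard facts: $h(f(y))=d\,h(y)+O(1)$, and a global function field has only finitely many elements of bounded height. Together they show that $h(f^n(\alpha))/d^n$ has a positive limit when $\alpha$ has infinite orbit.

\subsection{Ramification}

The first step is the same as in \cite{Sil93}.

\begin{lemma}
\label{lem:pullback}
Suppose that $d_s\ge2$ and that $\beta$ is not exceptional, and let $\varepsilon>0$. For each sufficiently large $j$ the following holds. If $y\in\bP^1(K)$ has sufficiently large height and $\lambda_v(f^j(y),\beta)\ge\varepsilon h(f^j(y))$, then $\lambda_v(y,\beta')\ge3h(y)$ for some $\beta'\in f^{-j}(\beta)$.
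\end{lemma}

\begin{proof}
By the Riemann--Hurwitz inequality for the separable part of $f$, at most two points have ramification index $d$. Let $\beta'\in f^{-j}(\beta)$. If three consecutive terms of $\beta',f(\beta'),\dots,f^{j-1}(\beta')$ had index $d$, two of them would coincide. Then $\beta$ would lie on a cycle of totally ramified points, and it would be exceptional. Hence the ramification index $e_j(\beta')$ of $f^j$ at $\beta'$ is at most $d^j(1-1/d)^{\lfloor j/3\rfloor}$.

For fixed $j$, functoriality of local heights gives
$$\lambda_v(f^j(y),\beta)=\sum_{\beta'\in f^{-j}(\beta)}e_j(\beta')\lambda_v(y,\beta')+O(1).$$
Since $y$ cannot be close to two distinct points $\beta'$, all terms but one are bounded. As $h(f^j(y))=d^jh(y)+O(1)$, any $j$ with $(1-1/d)^{\lfloor j/3\rfloor}\le\varepsilon/4$ will do.
\end{proof}

\subsection{Wronskians and good approximations}

Let $L$ be a global function field with constant field $\kappa$. For a separating element $t\in L$, let $D_t^{(i)}$ be the Hasse derivatives with respect to $t$. Let $g=(g_1,\dots,g_r)$ be a family of $\kappa$-linearly independent elements of $L$. We need the following facts.
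\begin{enumerate}
\item[(W1)] (St\"ohr--Voloch \cite[\S1]{SV86}.) There is a lexicographically least sequence $\nu_1<\dots<\nu_r$, the \emph{order sequence}, such that $W_t(g):=\det(D_t^{(\nu_i)}g_j)\ne0$. It does not change if $t$ is replaced by another separating element $t'$, or if $g$ is multiplied by $u\in L^*$. With $|\nu|=\sum\nu_i$,
$$W_t(ug)=u^rW_t(g),\qquad W_{t'}(g)=(dt/dt')^{|\nu|}W_t(g).$$
\item[(W2)] (Garcia--Voloch \cite{GV87}.) Let $Q$ be a power of $p$. The operators $D_t^{(i)}$ with $i<Q$ are $L^Q$-linear, and $g_1,\dots,g_r$ are linearly independent over $L^Q$ if and only if $\nu_r<Q$.
\end{enumerate}
For a place $w$ of $L$ with uniformizer $t_w$, put $m_w(g)=w(W_{t_w}(g))$. The operator $D_{t_w}^{(i)}$ preserves integrality at $w$ and lowers valuations by at most $i$. So, if $\chi$ is the degree of a canonical divisor of $L$, then (W1) gives
\begin{gather}
\sum_w\deg(w)m_w(g)=\chi|\nu|,\label{eq:W-sum}\\
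m_w(g)\ge r\min_jw(g_j),\qquad m_w(g)\ge\sum_jw(g_j)-|\nu|.\label{eq:W-local}
\end{gather}

The Wronskian in the next proof is the one that Steinmetz \cite{Ste86} used in Nevanlinna theory and that Wang \cite{Wan96} used for Roth's theorem over function fields of characteristic zero.

\begin{prop}
\label{prop:families}
Let $\beta\in\bP^1(\Kb)$. There are $c>0$, $r\in\N$ and a finite set $\Sigma\subset\Kb$ with the following property. Suppose that $y\in K$ has sufficiently large height and $\lambda_v(y,\beta)\ge3h(y)$, and let $Q$ be the largest power of $p$ with $Q\le c\,h(y)$. Then
\begin{equation}
\label{eq:family}
y=\frac{a_1b_1^Q+\dots+a_rb_r^Q}{a_1'b_1'^{\,Q}+\dots+a_r'b_r'^{\,Q}}\qquad\text{for some }a_i,b_i,a_i',b_i'\in\Sigma.
\end{equation}
\end{prop}

\begin{proof}
Since $\lambda_v(y,\infty)\le h(y)$, we may assume that $\beta\in\Kb$. All implied constants below are independent of $y$ and $Q$. Let $L$ be a finite normal extension of $K$ containing $\beta$, and let $H=[L:K]h(y)$ be the degree of the polar divisor of $y$ in $L$. The places $w\mid v$ of $L$ are conjugate under $\Aut(L/K)$. For each of them we can therefore choose a conjugate $\beta_w$ of $\beta$ with $w(y-\beta_w)=e(w/v)\,v(y-\beta)$ for all $y\in K$. For $y$ of large height, the hypothesis gives
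\begin{equation}
\label{eq:approx}
\sum_{w\mid v}\deg(w)\,w(y-\beta_w)\ge3H-O(1).
\end{equation}

Let $U_s$ be the $\kappa$-span of the monomials of degree at most $s$ in the $\beta_w$. Its dimension grows at most polynomially in $s$. So we can fix $s$ such that $m=\dim U_s$ and $m'=\dim U_{s+1}$ satisfy $m'\le3m/2$. Extend a basis $a_1,\dots,a_m$ of $U_s$ to a basis $a_1,\dots,a_{m'}$ of $U_{s+1}$, and put
$$g=(a_1,\dots,a_{m'},a_1y,\dots,a_my),\qquad r=m+m'\le5m/2.$$

Let $Q$ be any power of $p$ such that $g$ is linearly independent over $L^Q$. Then $|\nu|\le rQ$ by (W2). For $w\mid v$, replacing each $a_jy$ by $a_j(y-\beta_w)$ does not change the Wronskian, because $a_j\beta_w\in U_{s+1}$. The second inequality in \eqref{eq:W-local} then gives $m_w(g)\ge m\,w(y-\beta_w)-O(Q)$. At the other places we use the first inequality in \eqref{eq:W-local}. By \eqref{eq:W-sum} and \eqref{eq:approx},
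$$\chi|\nu|\ge3mH-rH-O(Q)\ge mH/2-O(Q).$$
Thus $H=O(Q)$. Consequently, if $c$ is small enough and $Q$ is chosen as in the statement, then $g$ is linearly dependent over $L^Q$. We fix such a $c$. By the choice of $Q$ we have $H=O(Q)$, with a new implied constant.

Choose a minimal $L^Q$-dependent subfamily $(g_j)_{j\in J}$ and a relation $\sum_{j\in J}b_j^Qg_j=0$ with $b_j\in L^*$ and one $b_j$ equal to $1$. We claim that the $b_j$ have bounded height. By (W2), the matrix $(D_t^{(i)}g_j)_{i<Q,\,j\in J}$ has rank $|J|-1$, and $(b_j^Q)_j$ spans its kernel. Each column is a linear combination of the others, so deleting a column does not affect the linear relations among the rows. Hence the families $g^{[j]}=(g_i)_{i\in J\setminus\{j\}}$ all have the same order sequence $\nu$, and $|\nu|\le rQ$. By Cramer's rule, $(b_j^Q)_j$ is proportional to $(\pm W_t(g^{[j]}))_j$. By (W1) and \eqref{eq:W-local}, the projective height of this vector over $L$ is
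$$\chi|\nu|-\sum_w\deg(w)\min_jm_w(g^{[j]})\le O(Q)+rH=O(Q).$$
Dividing by $Q$ proves the claim. So the $b_j$ lie in a finite set.

The relation has the form $A+A'y=0$, where $A$ and $A'$ are sums of terms $a_ib_j^Q$. For large $Q$, the fixed elements $a_1,\dots,a_{m'}$ are linearly independent over $L^Q$ by (W2). If $A'$ were $0$, then $A$ would be $0$ too and the relation would be trivial. Thus $y=-A/A'$, which has the form \eqref{eq:family}.
\end{proof}

\subsection{Points of small canonical height}

Let $\hat h$ be the canonical height of $f$ on $\bP^1(\Kb)$. The next lemma is Baker's theorem \cite[Theorem~1.6]{Bak09}, with the observation that his proof gives a constant independent of the field.

\begin{lemma}
\label{lem:baker}
Suppose that $f$ is not isotrivial. There is $\varepsilon_0>0$ such that, for every finite extension $L$ of $kK$, only finitely many $y\in\bP^1(L)$ satisfy $\hat h(y)<\varepsilon_0$.
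\end{lemma}

\begin{proof}
For each place $w$ of $kK$, let $\C_w$ be the completed algebraic closure of the completion at $w$, and let $g_w$ be the Arakelov--Green function of $f$ on $\bP^1(\C_w)^2$. With compatible normalizations, the following hold \cite{Bak09}.
\begin{enumerate}
\item[(a)] For distinct $y,y'\in\bP^1(L)$, the number $\hat h(y)+\hat h(y')$ is the sum over $w$ of the average of $g_w(\iota y,\iota y')$ over the $kK$-embeddings $\iota\colon L\to\C_w$.
\item[(b)] If $f$ has potentially good reduction at $w$, then $g_w\ge0$.
\item[(c)] Otherwise, there are $b_w>0$ and a finite cover of $\bP^1(\C_w)$ such that $g_w(y,y')\ge b_w$ whenever $y,y'$ lie in the same member of the cover.
\item[(d)] Since $f$ is not isotrivial, the finite set of places as in (c) is nonempty.
\end{enumerate}
Any infinite subset of $\bP^1(L)$ contains distinct points $y,y'$ such that $\iota y$ and $\iota y'$ lie in a common member of the cover, for every $w$ as in (c) and every $\iota$. Then $\hat h(y)+\hat h(y')\ge\sum b_w$. We take $\varepsilon_0=\frac12\sum b_w$.
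\end{proof}

\subsection{Self-maps with normal iterates}

We call a finite morphism of curves over $k$ \emph{normal} if the extension of function fields is normal, or equivalently, if the extension of their perfect closures is Galois. The fibres of such a morphism are the orbits of its deck group. The maps that arise in the next lemma are those underlying the dynamically affine maps of \cite{Bri16}.

\begin{lemma}
\label{lem:group}
Let $Z$ be a smooth projective irreducible curve over $k$, and let $\varphi\colon Z\to Z$ have separable degree at least $2$. Suppose that all iterates of $\varphi$ are normal. Then there is a dense open set $G\subseteq Z$ with $\varphi^{-1}(G)=G$, and a group law making $G$ an elliptic curve, $\bG_m$ or $\bG_a$, such that $\varphi$ is an endomorphism of $G$.
\end{lemma}

\begin{proof}
By Riemann--Hurwitz, $Z$ has genus at most $1$. In genus $1$ we take a fixed point of $\varphi$ as the origin. So let $Z=\bP^1$, and let $\Gamma_i\subset\operatorname{PGL}_2(k)$ be the deck group of $\varphi^i$. These finite groups increase, and their union $\Gamma$ is infinite. For $i'>i$, the group $\Gamma_i$ is normal in $\Gamma_{i'}$, because $\varphi^{i'-i}$ is normal.

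Hence $\Gamma$ preserves the finite set of points fixed by some nontrivial element of $\Gamma_i$. As $\Gamma$ is infinite, this set has at most two elements. So the set $B$ of points fixed by some nontrivial element of $\Gamma$ has one or two elements. Every element of $\Gamma$ preserves $B$ and has a fixed point in it, so it fixes $B$ pointwise. Therefore $\varphi^{-i}(\varphi^i(a))=\{a\}$ for all $a\in B$ and all $i$. The case $i=2$ shows that $\{\varphi(a)\}$ is a fibre of $\varphi$, so $\varphi(a)\in B$. It follows that $\varphi^{-1}(B)=B$, and we put $G=Z\setminus B$.

If $B=\{0,\infty\}$, then $\varphi(z)=z^{\pm\deg\varphi}$ after a scaling. If $B=\{\infty\}$, then $\varphi$ is a polynomial and $\Gamma_1$ consists of the translations by a finite subgroup $V\subset k$. In that case $\varphi=c\prod_{a\in V}(z-a)^{p^e}+c'$ for some $c,c'\in k$ and $e\ge0$. This polynomial becomes additive when we move the origin to a finite fixed point.
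\end{proof}

\subsection{Orbits in algebraic groups}

Turning a return problem into an equation in a ring of endomorphisms containing Frobenius is a standard device; see \cite{MS04,CGSZ21}. We combine it with two facts on the equation $u+u'=1$ in $S$-units. In a number field it has finitely many solutions (Siegel--Mahler; see \cite{Lan60}). In a global function field it has finitely many solutions for which $u$ is not a $p$-th power, since these have bounded height (Mason \cite{Mas84}).

\begin{prop}
\label{prop:unit}
Let $G$ be an elliptic curve, $\bG_m$ or $\bG_a$ over $\F_q$, with Frobenius endomorphism $F$. Let $\varphi$ be an endomorphism of $G$ over $\F_q$ of separable degree at least $2$. Let $y,A,B\in G(\Kb)$ with $y\notin G(k)$, and suppose that
$$I=\{n\in\N_0\colon\varphi^n(y)=A+F^\mu(B)\text{ for some }\mu\in\N_0\}$$
is infinite. Then $G=\bG_a$, the map $\varphi$ is of Artin--Schreier type, and $I$ is contained in a finite union of $p$-progressions.
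\end{prop}

\begin{proof}
The ring $\cO$ of endomorphisms generated by $\varphi$ and $F$ is a commutative domain. Its nonzero elements act bijectively on $G(\Kb)/G(k)$, which is therefore a vector space over the fraction field $\cF$ of $\cO$. Applying a linear form that sends $y$ to $1$, we get $a,b\in\cF$ such that
\begin{equation}
\label{eq:unit}
\varphi^n=a+bF^{\mu}
\end{equation}
for each $n\in I$ and the corresponding $\mu$. Comparing separable degrees shows that $\varphi^m\ne F^l$ for all $m\ge1$ and $l\in\Z$. Since $I$ has at least two elements, it follows that $ab\ne0$. The elements $u_n=\varphi^n/a$ are distinct, and $u_n$ and $1-u_n$ lie in a fixed finitely generated subgroup of $\cF^*$. If $G\ne\bG_a$, then $\cF$ is a number field and this is impossible.

So $G=\bG_a$. Let $\tau(z)=z^p$. Then $\cO$ lies in the twisted polynomial ring $\F_q\{\tau\}$, which is a finite module over $\F_p[F]$. Hence $\cF$ is a global function field. For all but finitely many $n\in I$ the element $u_n$ is nonconstant, and then $u_n=u^{p^j}$ with $j\ge0$ and $u$ in a fixed finite set. As $\varphi$ is not a root of unity, there is a place $w$ of $\cF$ with $w(\varphi)\ne0$. The equality
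$$n\,w(\varphi)=p^jw(u)+w(a)$$
shows that $I$ is contained in a finite union of $p$-progressions.

Fix a value of $u$ that occurs infinitely often. Each of $j$ and $\mu$ then determines $n$. So there are two solutions with $n<n'$, $j<j'$ and $\mu<\mu'$. Taking quotients, we obtain
$$u^\ell=\varphi^m,\qquad(1-u)^\ell=F^l,$$
where $\ell=p^{j'}-p^j$, $m=n'-n$ and $l=\mu'-\mu$. We view $\cF$ inside the skew field $k((\tau))$. Let $\psi=1-u$ and let $i$ be its order in $\tau$. Then $i\ge1$ and $\psi^\ell=F^l=\tau^{i\ell}$. For $c\in\F_{p^{i\ell}}$ put
$$P(c)=\sum_{s=0}^{\ell-1}\psi^{\ell-1-s}\,c\,\tau^{is}=\sum_{s=0}^{\ell-1}\psi^{\ell-1-s}\tau^{is}\,c^{p^{-is}}.$$
Then $\psi P(c)-P(c)\tau^i=\tau^{i\ell}c-c\,\tau^{i\ell}=0$. The $\ell$ automorphisms $c\mapsto c^{p^{-is}}$ of $\F_{p^{i\ell}}$ are distinct. By Dedekind's lemma there are $c_1,\dots,c_\ell$ for which the matrix $(c_e^{p^{-is}})_{s,e}$ is invertible, so some $P(c)$ is nonzero.

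Since $\cO$ is finite over $\F_p[F]$, there is a nonzero $\Delta\in\F_p[F]$ with $\Delta\psi^s\in\cO$ for all $s<\ell$. Then $\pi_0=\Delta P(c)$ is a nonzero element of $k\{\tau\}$, and $u\pi_0=\pi_0(1-\tau^i)$. Therefore $\varphi^m\pi_0=\pi_0(1-\tau^i)^\ell$, which says that $\varphi^m\circ\pi_0=\pi_0\circ\wp_{p^i}^\ell$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} for non-isotrivial maps}
\label{sec:noniso}

We start with some reductions that serve for all $f$.

\begin{remark}
\label{rem:reduce}
We may replace $K$ by a finite extension, and we may conjugate $f$, $\alpha$, $\beta$ by a M\"obius transformation. Indeed, up to a finite set, $R$ is contained in the corresponding set for the new data with a smaller $\varepsilon$. In particular, if $f$ is isotrivial, we assume from now on that $f\in k(z)$.
\end{remark}

\subsection{Purely inseparable maps}
\label{subsec:insep}

Suppose that $d_s=1$. Then $f$ has $d+1\ge3$ distinct fixed points. After moving three of them to $0,1,\infty$ we have $f(z)=z^d$. All points of $\bP^1(k)$ are exceptional for this map, so $\beta$ is a nonconstant element of $K$. Choose $M$ with $\beta\notin K^{p^M}$. Since $K\cap K_v^{p^M}=K^{p^M}$, the point $\beta$ lies outside the compact set $\bP^1(K_v^{p^M})$. This set contains $f^n(\alpha)$ for $n\ge M$. Hence $\lambda_v(f^n(\alpha),\beta)$ is bounded for $n\ge M$, and $R$ is finite.

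\subsection{General setup}
\label{subsec:setup}

From now until the end of the proof we assume that $d_s\ge2$ and that $R$ is infinite. Let $\cU$ be any nonprincipal ultrafilter on $\N_0$ containing $R$. ``Almost all $n$'' will mean all $n$ in a member of $\cU$.

Let $\Omega$ be the ultrapower of $\Kb$ along $\cU$. It is an algebraically closed field, and it contains $\Kb$ as the classes of constant sequences. Put $M(n)=\lfloor n\log d/\log p\rfloor$, and consider the second embedding
$$\sigma\colon\Kb\longrightarrow\Omega,\qquad a\longmapsto\bigl(a^{p^{M(n)}}\bigr)_n.$$
Its image $K'$ is an algebraically closed field of transcendence degree $1$ over $k$. It does not change if we alter $M(n)$ by a bounded amount. Hence, for any power $q>1$ of $p$, the elements of $K'$ are the classes of the sequences
\begin{equation}
\label{eq:Kprime}
\bigl(a^{q^{\mu(n)}}\bigr)_n,\qquad a\in\Kb,\quad \mu(n)=\lfloor n\log d/\log q\rfloor.
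\end{equation}

If $a\in\Kb\setminus k$, then $\sigma(a)\notin\Kb$, so $\sigma(a)$ is transcendental over $\Kb$. Thus $\Kb$ and $K'$ are algebraically independent over $k$. As $k$ is algebraically closed, they are linearly disjoint over $k$. Let
$$\Lambda=\Kb K'\subset\Omega$$
be their compositum. It is a perfect field, on which $\Aut(\Kb/k)\times\Aut(K'/k)$ acts. Each element of $\Lambda$ lies in $LL'$ for some function fields of curves $L\subset\Kb$ and $L'\subset K'$ over $k$. We regard such an element as a rational function, defined over $L$, on the smooth projective curve $C'$ with $k(C')=L'$.

For $j\ge0$ let $X_j\in\Omega$ be the class of the sequence $(f^{n-j}(\alpha))_n$. Then $f(X_{j+1})=X_j$. Also $X_j\notin\Kb$, because $\alpha$ has infinite orbit.

\begin{lemma}
\label{lem:Lambda}
We have $X_j\in\Lambda$ for all $j\ge0$.
\end{lemma}

\begin{proof}
It suffices to treat large $j$. By Lemma~\ref{lem:pullback}, there is $\beta'\in f^{-j}(\beta)$ such that $y=f^{n-j}(\alpha)$ satisfies $\lambda_v(y,\beta')\ge3h(y)$ for almost all $n$. Proposition~\ref{prop:families} then gives an expression \eqref{eq:family} for $y$, with an exponent $Q_n$. Both $Q_n$ and $p^{M(n)}$ lie between two positive constant multiples of $d^n$. So there is $i\in\Z$ with $Q_n=p^{M(n)+i}$ for almost all $n$. Since $\Sigma$ is finite, the elements of $\Sigma$ in \eqref{eq:family} are also the same for almost all $n$. The class of $(b^{Q_n})_n$ is $\sigma(b^{p^i})\in K'$, and the lemma follows.
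\end{proof}

\subsection{Specialization}

The next statement proves Theorem~\ref{thm:main} for non-isotrivial maps.

\begin{prop}
\label{prop:isotrivial}
Under the assumptions of Section~\ref{subsec:setup}, the map $f$ is isotrivial.
\end{prop}

\begin{proof}
Write $X_0=\sum a_ib_i/\sum a_ib_i'$, with $a_i\in\Kb$ linearly independent over $k$ and $b_i,b_i'\in K'$. Quotients of $k$-linear combinations of the $a_i$ have bounded Weil height. Let $H$ be a bound for their canonical heights.

Fix $j$. Choose $L\supseteq kK$ and $L'=k(C')$ such that $a_i\in L$, $b_i,b_i'\in L'$ and $X_j\in LL'$. Then $X_j$ is a nonconstant function on $C'$ defined over $L$, so it takes infinitely many values $X_j(s)\in\bP^1(L)$ at the points $s\in C'(k)$. For all but finitely many $s$,
$$d^j\,\hat h(X_j(s))=\hat h(X_0(s))\le H.$$
If $f$ were not isotrivial, this would contradict Lemma~\ref{lem:baker} for large $j$.
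\end{proof}

\section{Proof of Theorem~\ref{thm:main} for isotrivial maps}
\label{sec:iso}

We keep the notation and assumptions of Section~\ref{subsec:setup}. By Proposition~\ref{prop:isotrivial} and Remark~\ref{rem:reduce}, we have $f\in k(z)$.

\subsection{Two commuting Galois actions}
\label{subsec:two}

First we note that $X_0\notin K'$. Otherwise $f^n(\alpha)=a^{p^{M(n)}}$ for a fixed $a$ and almost all $n$. Comparing two such $n$ gives $f^m(x)=x^{p^l}$ with $m\ge1$, $l\ge0$ and $x$ in the orbit of $\alpha$. Points of $\bP^1(k)$ have finite orbit, so $x$ is transcendental over $k$. Then $f^m(z)=z^{p^l}$, contrary to $d_s\ge2$.

So $X_0$ is transcendental over both $\Kb$ and $K'$. Choose $L,L'$ with $X_0\in LL'$, and put
$$\cG_1=\Aut(\Kb/L)=\Aut(\Lambda/LK'),\qquad\cG_2=\Aut(K'/L')=\Aut(\Lambda/\Kb L').$$
These two groups commute with each other and fix $X_0$ and $f$. The extension $\Kb(X_j)/\Kb(X_0)$ has separable degree $d_s^j$, and $\Lambda/\Kb L'$ is normal. Hence
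$$|\cG_2X_j|=[\Kb L'(X_j):\Kb L']_{\mathrm{sep}}\ge\frac{d_s^j}{[\Kb L':\Kb(X_0)]}.$$
Since $f$ has coefficients in $k\subset K'$, we get in the same way $|\cG_1X_j|\ge d_s^j/[LK':K'(X_0)]$.

The quotient $|\cG_iX_{j+1}|/|\cG_iX_j|$ is the size of the orbit of $X_{j+1}$ under the stabilizer of $X_j$, so it is an integer at most $d_s$. By the lower bounds just proved, there is $j_1$ such that it equals $d_s$ for all $j\ge j_1$ and $i=1,2$. Put
$$z_j=X_{j_1+j},\qquad T_j=f^{-j}(z_0),$$
and let $\cH_i$ be the stabilizer of $z_0$ in $\cG_i$. The set $T_j$ has $d_s^j$ elements. So it is contained in $\Lambda$, and each of $\cH_1$, $\cH_2$ acts transitively on it. As the two actions commute, we conclude that
\begin{equation}
\label{eq:regular}
\text{an element of $\cH_2$ that fixes $z_j$ fixes $T_j$ pointwise.}
\end{equation}

\subsection{Construction of an algebraic group}

\begin{lemma}
\label{lem:cover}
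There are a smooth projective irreducible curve $Z$, a Galois cover $\pi\colon Z\to\bP^1$ and a morphism $\varphi\colon Z\to Z$, all defined over $k$, such that:
\begin{enumerate}
\item[(a)] $\pi\circ\varphi=f\circ\pi$;
\item[(b)] all iterates of $\varphi$ are normal;
\item[(c)] for all large $i$, every point of $Z(\Omega)$ above $X_i$ lies in $Z(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_j$ be the perfect closure of $k(z_j)$, and let $P_\infty=\bigcup_jP_j$. Let $N\subset\Lambda$ be the perfect closure of the field generated over $k$ by all the $T_j$. It is a Galois extension of $P_0$, on which $\cH_2$ acts. Let $E$ be the fixed field of $\cH_2$ in $N$.

The fixed field $\Lambda^{\cH_2}$ is the perfect closure of $\Kb L'(z_0)$, so it is finite over $\Kb P_0$. Since $z_0$ is transcendental over $\Kb$, the fields $N$ and $\Kb$ are linearly disjoint over $k$. Hence
$$[E:P_0]=[\Kb E:\Kb P_0]\le[\Lambda^{\cH_2}:\Kb P_0]<\infty.$$
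The group $\cH_2$ is compact, so it maps onto $\operatorname{Gal}(N/E)$. By transitivity and \eqref{eq:regular},
\begin{equation}
\label{eq:galois}
EP_j=E(T_j)\text{ is Galois of degree $d_s^j$ over $E$.}
\end{equation}
In particular $N=EP_\infty$ is finite over $P_\infty$.

The rule $z_j\mapsto z_{j+1}$ defines a $k$-automorphism of $P_\infty$. Extend it to an automorphism $\theta$ of the algebraic closure of $P_\infty$ in $\Omega$. Then $\theta(T_j)\subseteq T_{j+1}$, so $\theta(N)\subseteq N$. These two fields have the same finite degree over $P_\infty$, so $\theta(N)=N$.

Write $E=P_0(\xi)$. After replacing $\xi$ by $\xi^{p^e}$ for a large $e$, we may assume that $\xi$ is separable over $k(z_0)$. Since $N=P_\infty(\xi)$, we can fix $j$ such that $EP_j=P_j(\xi)$ contains $\theta^{-1}(\xi)$ and all conjugates of $\xi$ over $k(z_0)$. Put $E_0=k(z_j,\xi)$. Its perfect closure is $EP_j$, so $E_0$ consists of the elements of $EP_j$ that are separable over $k(z_j)$. Therefore $E_0$ is Galois over $k(z_j)$. Moreover, $\theta^{-1}(z_j)=f(z_j)$, and $\theta^{-1}(\xi)$ is separable over $k(f(z_0))\subset k(z_j)$. Thus $\theta^{-1}(E_0)\subseteq E_0$.

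Let $Z$ be the curve with function field $E_0$. The function $z_j$ defines $\pi$, the embedding $\theta^{-1}$ defines $\varphi$, and (a) holds. In particular $\varphi$ has separable degree $d_s$.

The field extension given by $\varphi^i$ is isomorphic to $\theta^i(E_0)/E_0$. On perfect closures it becomes $\theta^i(EP_j)/EP_j$, of degree $d_s^i$. The field $\theta^i(EP_j)$ contains $z_{j+i}$, so by \eqref{eq:galois} it equals $EP_{j+i}$ and is Galois over $EP_j$. This proves (b).

Finally, the embedding $\theta^i\colon E_0\to N\subset\Lambda$ is a point of $Z(\Lambda)$ above $z_{j+i}$. As $\pi$ is Galois over $k$, we obtain (c).
\end{proof}

We apply Lemma~\ref{lem:group} to $\varphi$, and obtain a group $G\subseteq Z$, written additively. Choose $y\in Z(\Kb)$ with $\pi(y)=\alpha$. Since $\alpha\notin\bP^1(k)$, we have $y\in G(\Kb)\setminus G(k)$. Let $Y_j\in G(\Omega)$ be the class of $(\varphi^{n-j}(y))_n$. Then $\pi(Y_j)=X_j$ and $\varphi(Y_{j+1})=Y_j$. By Lemma~\ref{lem:cover}(c), we have $Y_j\in G(\Lambda)$ for all large $j$, and hence for all $j$.

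\subsection{Separation of variables}

\begin{lemma}
\label{lem:split}
We have $Y_0\in G(\Kb)+G(K')$.
\end{lemma}

\begin{proof}
Enlarge $L$ and $L'=k(C')$ so that $Y_0\in G(LL')$. For each $j$, choose a finite extension $k(C_j')\subset K'$ of $L'$ such that $Y_j$ is a morphism $C_j'\to Z$ defined over $\Kb$. Let $s,s'\in C'(k)$ lie outside the finite set of points that $Y_0$ maps to $Z\setminus G$. Choose $s_j,s_j'\in C_j'(k)$ above $s,s'$. Since $\varphi^{-1}(G)=G$, we may put
$$u_j=Y_j(s_j)-Y_j(s_j')\in G(\Kb).$$
Then $\varphi^j(u_j)=u_0=Y_0(s)-Y_0(s')\in G(L)$.

Let $g\in\Aut(\Kb/L)$. As $g$ fixes $Y_0$, the difference $gY_j-Y_j$ lies in $\ker\varphi^j\subset G(k)$. It is therefore a constant map on $C_j'$. Since $g$ commutes with evaluation at $k$-points, it fixes $u_j$. So $u_j$ is defined over the perfect closure of $L$.

If $u_0\notin G(k)$, then $k(u_j)/k(u_0)$ has separable degree $d_s^j$. This gives $d_s^j\le[L:k(u_0)]$ for all $j$, which is absurd. Hence $u_0\in G(k)$.

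Now fix $s'$ and put $A=Y_0(s')\in G(\Kb)$. We have shown that the rational map $Y_0-A$ from $C'$ to $G$ sends all but finitely many $k$-points to $k$-points. Its graph has a dense set of $k$-points, so the map is defined over $k$. In other words, $Y_0-A\in G(L')$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thm:main}}

Choose $q$ such that $G$ and $\varphi$ are defined over $\F_q$, and let $F$ be the Frobenius endomorphism. By Lemma~\ref{lem:split} and \eqref{eq:Kprime}, there are $A,B\in G(\Kb)$ with
$$\varphi^n(y)=A+F^{\mu(n)}(B)$$
for almost all $n$. By Proposition~\ref{prop:unit}, we have $G=\bG_a$ and $\varphi$ is of Artin--Schreier type. By Lemma~\ref{lem:cover}(a), so is $f$. Together with Section~\ref{subsec:insep}, this shows that $R$ can be infinite only if $f$ is of Artin--Schreier type, which is (ii).

Proposition~\ref{prop:unit} also shows that $\cU$ contains a finite union of $p$-progressions, and hence a single $p$-progression. This holds for every nonprincipal ultrafilter $\cU$ containing $R$. Suppose that finitely many $p$-progressions never cover $R$. Then the sets $R\setminus P$, with $P$ a $p$-progression, have the finite intersection property, so they lie in an ultrafilter. This ultrafilter contains $R$ and no $p$-progression, and it is nonprincipal because singletons are $p$-progressions. This contradiction proves (i).\qed

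\subsection{The converse and two consequences}

\begin{prop}
\label{prop:converse}
Let $f\in K(z)$ be of Artin--Schreier type. After a finite extension of $K$, there are a point $\alpha$ with infinite orbit, a non-exceptional point $\beta$ and a place $v$ for which \eqref{eq:limit} fails.
\end{prop}

\begin{proof}
Let $f^m\circ\pi=\pi\circ\wp_Q^\ell$, and extend $K$ so that $\pi\in K(z)$. Exceptional points are periodic, so they have bounded height. We can therefore choose a nonconstant $t\in K$ such that $\beta=\pi(t)$ is not exceptional. Let $v$ be a zero of $t$. Choose $r\in\{0,\dots,\ell-1\}$ with $p^j\equiv r\pmod\ell$ for infinitely many $j$, and put $\alpha=\pi(\wp_Q^r(t))$. For these $j$ and $n=m(p^j-r)/\ell$,
$$f^n(\alpha)=\pi\bigl(\wp_Q^{p^j}(t)\bigr)=\pi\bigl(t-t^{Q^{p^j}}\bigr).$$
The height of this point is $\deg(\pi)h(t)Q^{p^j}+O(1)$, so the orbit is infinite. Since $\pi$ is Lipschitz for the chordal metric, $\lambda_v(f^n(\alpha),\beta)\ge Q^{p^j}-O(1)$.
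\end{proof}

\begin{cor}
\label{cor:integral}
Let $f$, $\alpha$, $\beta$ be as in Theorem~\ref{thm:main}, and let $S$ be a finite set of places of $K$. The set of $n$ for which $f^n(\alpha)$ is $S$-integral relative to $\beta$ is contained in a finite union of $p$-progressions. It is finite if $f$ is not of Artin--Schreier type.
\end{cor}

\begin{proof}
We may assume that $S$ is nonempty. By the product formula, $\sum_v\lambda_v(y,\beta)=h(y)+h(\beta)$ for $y\ne\beta$. So an $S$-integral point $y$ satisfies $\lambda_v(y,\beta)\ge h(y)/|S|$ for some $v\in S$. Now apply Theorem~\ref{thm:main} at each $v\in S$.
\end{proof}

\begin{cor}
\label{cor:mult}
Let $f\in k(z)$ have degree $d\ge2$, and suppose that $f$ is not of Artin--Schreier type. Then, for every $a\in\bP^1(k)$, the multiplicity of $a$ as a fixed point of $f^n$ is $o(d^n)$ as $n\to\infty$.
\end{cor}

\begin{proof}
We may assume that $a=0$ and $f\in\F_q(z)$. Take $K=\F_q(t)$ and $\alpha=\beta=t$, and let $v$ be the place $t=0$. The point $t$ has infinite orbit, so it is not exceptional. The multiplicity in question is $\lambda_v(f^n(t),t)/\deg(v)$, while $h(f^n(t))=d^n\deg(v)$. So the assertion is a case of Theorem~\ref{thm:main}~(ii).
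\end{proof}

\end{document}
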